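# Planar Shortest Paths and Weighted LIS Can Be Nearly Work-efficient with Polylogarithmic Span

Claude

*Autonomous unpublished manuscript*

## Abstract

A parallel algorithm that follows the dependences of a sequential one can often keep the sequential work bound. Its span, however, is at least the length of the longest dependence chain, which can be linear. Shen, Wan, Gu and Sun (SPAA 2022) gave such algorithms for single-source shortest paths (SSSP) and for the weighted longest increasing subsequence (LIS). We remove the dependence length from the span for planar SSSP and for weighted LIS.

Our main result is a deterministic algorithm for SSSP in planar digraphs with arbitrary real weights, negative ones included, with $\tilde O(n)$ work and polylogarithmic span. The best previous span at this work was $\tilde O(n^{1/6})$, and polylogarithmic span required $\tilde O(n^{3/2})$ work. The same new bounds follow for maximum flow, minimum cut, bipartite perfect matching and minimum ratio cycle in planar graphs. The key step doubles the number of hops covered by a table of distances using only logarithmically many Bellman–Ford steps per source.

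We also solve weighted LIS with real weights in $\tilde O(n)$ work and polylogarithmic span. Previous nearly work-efficient algorithms have span proportional to the LIS length.

## 1 Introduction

Ideally, a parallel algorithm does about as much *work* as the best sequential algorithm and has polylogarithmic *span*. For many textbook greedy and dynamic programming (DP) algorithms, each property is easy to get alone. Matrix squaring gives low span with polynomially more work, while following the sequential algorithm gives low work and little parallelism.

Shen, Wan, Gu and Sun [25] studied how far the second route goes. They give each object a *rank*, its depth in the dependence graph, and process one rank per round. For LIS and its weighted version, this takes $\tilde O(n)$ work and $\tilde O(k)$ span, where $k$ is the LIS length. For Dijkstra's algorithm, the rank of a vertex is its depth in the shortest-path tree, and they use an upper bound on it. In both problems the rank can be linear. Planar graphs are a natural bad case: even the unweighted square grid has rank $\Theta(\sqrt n)$, and Shen et al. report a lack of parallelism on road networks.

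Two approaches are known to go below the rank for these problems. The first exploits the form of the weights. Klein and Subramanian [17] gave a nearly work-efficient planar SSSP algorithm with polylogarithmic span for *nonnegative integer* weights, with bounds that depend on the largest weight. Cao, Huang and Su [5] achieved near-linear work and polylogarithmic span for *unweighted* LIS. These restrictions matter. For instance, planar flow and matching reduce to shortest paths with negative weights [23].

The second approach computes distances between separator vertices, and it handles all weights. It needs all-pairs distances in a dense graph on about $\sqrt n$ vertices. Repeated squaring then gives polylogarithmic span with $\tilde O(n^{3/2})$ work [6]. Karczmarz and Sankowski [13] reached $\tilde O(n)$ work with $\tilde O(n^{1/6})$ span. To our knowledge, neither bound has been improved.

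**Contributions.** We obtain near-linear work and polylogarithmic span together, deterministically and for arbitrary real weights. Table 1 lists the results.

| Problem | Previous work | Previous span | Our work | Our span |
|---|---|---|---|---|
| Planar SSSP and negative cycles | $\tilde O(n)$ | $\tilde O(n^{1/6})$ [13] | $\tilde O(n)$ | $\tilde O(1)$ |
| Planar feasible flow, bipartite perfect matching | $\tilde O(n)$ | $\tilde O(n^{1/6})$ [13] | $\tilde O(n)$ | $\tilde O(1)$ |
| Directed planar maximum flow, minimum cut | $\tilde O(n)$ † | $\tilde O(n^{1/6})$ † [13] | $\tilde O(n)$ | $\tilde O(1)$ |
| Planar minimum ratio cycle | $\tilde O(n^{9/8})$ | sequential [13] | $\tilde O(n)$ | $\tilde O(1)$ |
| Weighted LIS | $\tilde O(n)$ | $\tilde O(k)$ [25, 10] | $\tilde O(n)$ | $\tilde O(1)$ |

**Table 1.** Previous and new bounds for input size $n$. Weights and capacities are real, except that † assumes polynomially bounded integers. Maximum flow and minimum cut refer to one source and one sink. The LIS length $k$ can be $n$.

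Our main technique is *rank doubling*. Suppose we know all shortest paths with at most $h$ hops. A shortest path with at most $2h$ hops first reaches some vertex $x$ after $h$ hops, and can then follow the known shortest-path tree of $x$. In that tree it uses $O(\log n)$ heavy paths. We cross each heavy path by jumps of length $1,2,4,\dots$, and each light edge by one Bellman–Ford step. We do not know $x$, so all candidates search at once, and each vertex forwards only the best candidate it has seen. We prove that the right candidate is never displaced.

Apart from initialization, this procedure accesses the graph only through Bellman–Ford steps. On the dense graphs that arise from planar separators, such a step takes work nearly linear in the number of *vertices*. This eliminates the cubic term of earlier algorithms.

For weighted LIS, the two halves of a subproblem combine by a single matrix product. The difficulty there is that the matrices have quadratic size. We show that they have near-linear descriptions, and we multiply these descriptions in parallel.

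In summary, we give:

- A deterministic algorithm for **planar SSSP with arbitrary real weights in $\tilde O(n)$ work and polylogarithmic span** (Theorem 4.5).
- The same bounds for **planar feasible flow, bipartite perfect matching, maximum flow, minimum cut and minimum ratio cycle** (Theorem 4.7).
- The same bounds for **weighted LIS** (Theorem 5.5).

## 2 Preliminaries

**Notations.** The input size is $n$, and $\tilde O(\cdot)$ hides factors polylogarithmic in $n$. The size of a graph counts its vertices and edges. A vertex set is *connected* if it induces a connected subgraph.

**Parallel Computational Model.** We use work and span in the binary-forking model [3]. A computation has ***cost*** $\tilde O(f)$ if it is deterministic, does $\tilde O(f)$ work, and has span $\tilde O(1)$.

Weights are added, subtracted and compared in unit time. Only the parametric search in Section 4.4 also multiplies and divides them. A weight may be a tuple of constant length. Tuples are added coordinatewise and compared lexicographically.

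**Plane Graphs.** We use these standard facts about a connected plane graph.

- **(P1)** The boundary of each face is one closed walk.
- **(P2)** If a vertex set and its complement are nonempty and connected, then the edges between them form a cycle in the dual.
- **(P3)** The edges outside a spanning tree $T^*$ of the dual form a spanning tree $T$. The fundamental cut of $e\in T$ is the cycle that $e$ closes in $T^*$.
- **(P4)** If distinct vertices $a,b,c,d$ occur in this order on the walk around a face, then every $a$–$c$ path meets every $b$–$d$ path.

**Parallel Primitives.** On inputs of size $m$, the following have cost $\tilde O(m)$: sorting, prefix sums, list ranking, subtree sums, connected components and spanning forests [12], and planar embedding [16]. So does building a 2D range tree, which answers rectangle sum and maximum queries in $\tilde O(1)$ time [27].

We also use the following result of Rozhoň, Haeupler, Martinsson, Grunau and Zuzic.

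**Theorem 2.1** ([24, Theorem 1.2], with unit lengths and $\varepsilon=1$). *Given a connected undirected graph with $m$ edges and a root, one can compute at cost $\tilde O(m)$ some edge lengths in $[1,2]$, together with the exact distances from the root and a shortest-path tree under these lengths.*

## 3 Rank Doubling

Consider a digraph on $S=\{1,\dots,s\}$ with weight matrix $M$, where $M(p,v)=\infty$ if there is no arc. A ***relaxation*** receives a vector $\omega$ indexed by $S$ and a priority order on $S$. For every $v$ it returns
$$\min_{p}\ \bigl(\omega(p)+M(p,v)\bigr)$$
and, if this is finite, the first minimizer $p$ in the priority order. In this section we compute all distances with $O(\log^2 s)$ relaxations per source. Until the proof of Theorem 3.3, assume that there is no negative cycle.

Replace every finite weight by the pair $\hat M(p,v)=(M(p,v),1)$. The *length* of a walk is its total $\hat M$-weight, so its last coordinate counts hops. Let $\delta(u,v)$ be the minimum length of a walk from $u$ to $v$. If it is finite, let $\mathrm{rank}(u,v)$ be its last coordinate. All shortest paths from $u$ to $v$ have exactly this many hops.

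Relaxations also apply to vectors with extra trailing coordinates, such as hop counts. Every arc adds the same amount to those coordinates, so it suffices to sort the vertices by them and use the result as the priority order.

A matrix $D$ is ***$h$-correct*** if every finite entry $D(u,v)$ is the length of a walk from $u$ to $v$, and $D(u,v)=\delta(u,v)$ whenever $\mathrm{rank}(u,v)\le h$. The matrix $\hat M$ with its diagonal set to $(0,0)$ is $1$-correct. Algorithm 1 doubles $h$.

The algorithm uses heavy paths [26]. In a rooted forest, each non-leaf marks the edge to one child with a largest subtree as *heavy*, and the other edges are *light*. A downward path has at most $L=\lfloor\log_2 s\rfloor$ light edges.

> **Algorithm 1: One phase of rank doubling**
>
> **Input:** an $h$-correct matrix $D$. **Output:** a matrix $D'$.
>
> 1. For every $x\in S$ in parallel, build a forest $F_x$ on $S$. Relax the vector $D(x,\cdot)$. If the minimizer $p$ returned for $v$ satisfies $D(x,p)+\hat M(p,v)=D(x,v)$, make $p$ the parent of $v$. Store each heavy path of $F_x$ in an array.
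> 2. For every $u\in S$ in parallel:
>    - (a) Call $x$ a *site* if $D(u,x)$ is finite and has exactly $h$ hops. Give each site $x$ the label $(D(u,x),x)$. Give all other vertices the label $\infty$.
>    - (b) Repeat $L+1$ times:
>      - *Jump steps.* For $j=0,\dots,L$ in turn, every vertex $y$ with a finite label $(\ell,x)$ looks up the vertex $z$ that lies $2^j$ edges below it on its heavy path in $F_x$. If $z$ exists, it is offered $(\ell+D(x,z)-D(x,y),\,x)$.
>      - *Relaxation step.* By one relaxation, every $z$ is offered the minimum of $(\ell+\hat M(y,z),\,x)$ over all $y$, where $(\ell,x)$ is the label of $y$.
>    - (c) Let $D'(u,v)$ be the minimum of $D(u,v)$ and the length in the label of $v$.
>
> In each step, offers are computed from the labels at the start of the step. Each vertex then keeps the lexicographic minimum of its label and its offers.

The hop count of $D(x,\cdot)$ increases by one along each edge of $F_x$, so $F_x$ is indeed a forest. If $z$ is a descendant of $y$, then $D(x,z)-D(x,y)$ is the length of the forest path from $y$ to $z$. Hence the search from $u$ maintains this invariant:

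$(\ast)$ *If $(\ell,x)$ is a label of $y$ or an offer to $y$, then $x$ is a site, and $\ell$ is $D(u,x)$ plus the length of a walk from $x$ to $y$.*

**Lemma 3.1.** *If $\mathrm{rank}(x,v)\le h$, then $F_x$ contains a downward path from $x$ to $v$. It is a shortest path, and $D(x,y)=\delta(x,y)$ for all $y$ on it.*

*Proof.* Use induction on the rank. Rank $0$ means $v=x$. Otherwise, the predecessor of $v$ on a shortest path has a correct entry in $D(x,\cdot)$. No entry is too small, so the relaxation in Step 1 returns a vertex $p$ with
$$D(x,p)+\hat M(p,v)=\delta(x,v)=D(x,v).$$
Thus $p$ is the parent of $v$. Since $\delta(x,v)\le\delta(x,p)+\hat M(p,v)$, we get $D(x,p)=\delta(x,p)$. Therefore $\mathrm{rank}(x,p)=\mathrm{rank}(x,v)-1$, and the induction hypothesis applies to $p$. ∎

**Lemma 3.2.** *The matrix $D'$ is $2h$-correct.*

*Proof.* By $(\ast)$, its finite entries are lengths of walks. Correct entries of $D$ remain correct. So fix $u,v$ with $h<\mathrm{rank}(u,v)\le 2h$.

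Call a site $x$ *optimal* if $D(u,x)+\delta(x,v)=\delta(u,v)$. The vertex reached after $h$ hops of a shortest $u$–$v$ path is an optimal site. Let $x$ be the optimal site with the smallest index. Comparing hop counts gives $\mathrm{rank}(x,v)\le h$. Let $P$ be the path from $x$ to $v$ given by Lemma 3.1. For $y\in P$, define the *target label*
$$\tau(y)=\bigl(D(u,x)+\delta(x,y),\ x\bigr).$$

We claim that no label of $y\in P$, and no offer to it, is smaller than $\tau(y)$. Suppose that $(\ell,x')$ is. By $(\ast)$,
$$\delta(u,v)\le D(u,x')+\delta(x',v)\le \ell+\delta(y,v)\le D(u,x)+\delta(x,y)+\delta(y,v)=\delta(u,v).$$
Equality holds throughout. So $x'$ is optimal and $\ell=D(u,x)+\delta(x,y)$. Then $(\ell,x')<\tau(y)$ forces $x'<x$, contradicting the choice of $x$. Consequently, a vertex of $P$ that is offered its target label takes it and keeps it.

Deleting the light edges splits $P$ into at most $L+1$ segments, each inside a heavy path. We show by induction that the first vertex of the $i$-th segment has its target label when the $i$-th repetition of Step 2(b) begins. For $i=1$ this vertex is $x$, and Step 2(a) applies.

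Suppose the $i$-th segment has $t$ edges, so that $t<2^{L+1}$. Number its vertices from $0$. Before jump step $j$, vertex number $t\bmod 2^j$ has its target label. This is true for $j=0$. If bit $j$ of $t$ is zero, it remains true for $j+1$. If the bit is one, this vertex jumps in $F_x$ and offers vertex number $t\bmod 2^{j+1}$ its target label.

After the jump steps, the last vertex of the segment therefore has its target label. The relaxation step passes the target label across the next light edge, if there is one. This completes the induction. In the end $v$ has the label $\tau(v)$, whose length is $\delta(u,v)$. ∎

**Theorem 3.3.** *Suppose that $M$ is given and that one relaxation has cost $\tilde O(R)$. Then at cost $\tilde O(sR+s^2)$ one can decide whether there is a negative cycle and, if there is none, compute all distances.*

*Proof.* Run $\lceil\log_2 s\rceil$ phases. For each source, a phase uses $O(\log s)$ relaxations, $O(\log^2 s)$ jump steps and one heavy-path decomposition. A jump step makes at most $s$ offers, which we resolve by sorting. This gives the cost. If there is no negative cycle, the final matrix is $\delta$ by Lemma 3.2.

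With negative cycles, the graphs $F_x$ are still forests, so the algorithm is well defined and has the same cost. With one more relaxation per source, test whether
$$D(u,v)\le D(u,p)+\hat M(p,v)\qquad\text{for all }u,p,v.$$
The test succeeds if $D=\delta$. Conversely, suppose it succeeds, and take any cycle and a vertex $u$ on it. Since $D(u,u)$ is finite, $D(u,\cdot)$ is finite along the cycle. Summing the inequalities around the cycle shows that its weight is nonnegative. ∎

## 4 Shortest Paths in Planar Graphs

In general sparse digraphs, the best published span for nearly work-efficient SSSP is $n^{1/2+o(1)}$, even with small nonnegative integer weights [24]. Recent progress concerns denser graphs [1] and work–span tradeoffs for real weights [11].

For planar graphs we follow the scheme of Fakcharoenphol and Rao [8]: decompose the graph recursively, and compute the distances between the boundary vertices of each piece. Karczmarz and Sankowski [13] identified the all-pairs computation in this scheme as the parallel bottleneck, and they used fast Bellman–Ford steps within it. We apply Theorem 3.3 there. Sections 4.1 and 4.2 develop variants of known tools. We prove them in full because we need a deterministic decomposition and exact control of ties.

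**Normalization.** Let $G_0$ be the input digraph and $\sigma$ the source. A negative loop is a negative cycle, and other loops can be deleted. Among parallel arcs keep a lightest one. We process the components of the underlying undirected graph separately. A component without $\sigma$ gets an arbitrary source and is only tested for negative cycles.

Embed the underlying simple graph. Replace each vertex of degree $d>3$ by a path of $d$ copies, and attach its edges to the copies in rotation order. Let $\sigma$ now denote any copy of the source. Assign weights as follows:

- An original arc of weight $w$ gets $(0,w,1)$.
- Both directions of a new path edge get $(0,0,0)$.
- A missing direction of an original edge gets $(1,0,0)$.

The result is a connected plane graph $G=(V,E)$ of size $O(n)$ and maximum degree at most $3$. Every edge has a finite weight in each direction.

A closed walk in $G$ is negative exactly when it uses no missing direction and its original weight is negative. So $G$ has a negative cycle if and only if $G_0$ does. If there is none, then a vertex is reachable in $G_0$ exactly when its distance in $G$ has first coordinate $0$. In that case the second coordinate is its distance in $G_0$.

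### 4.1 Recursive Decomposition

The next lemma combines distance levels and fundamental cycles, as Lipton and Tarjan [20] and Miller [22] do. Theorem 2.1 takes the place of breadth-first search.

**Lemma 4.1.** *Let $H$ be a connected simple plane graph with $k\ge2$ vertices and maximum degree at most $3$. At cost $\tilde O(k)$ one can partition its vertices into two connected sets of size at most $5k/6$, with $O(\sqrt k)$ edges between them.*

*Proof.* Apply Theorem 2.1 to the dual, with any root face $f_0$. Let $\phi$ be the resulting distances. Faces that share an edge differ in $\phi$ by at most $2$. Each face other than $f_0$ has a parent face whose value is smaller by at least $1$. Since degrees are at most $3$, two distinct faces that share a vertex also share an edge.

*Levels.* For an integer $t\ge1$, let $U_t$ be the set of vertices that lie on some face with $\phi<t$. It is connected, by (P1) and the parent relation. Let $E_t$ be the set of edges with exactly one endpoint in $U_t$. A face $f$ incident to an edge of $E_t$ has a vertex outside $U_t$ and a vertex inside it, so
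$$t\le\phi(f)<t+2. \tag{1}$$
Thus each edge belongs to at most two sets $E_t$, and $\sum_t|E_t|\le3k$.

Let $q=\lceil\sqrt k\rceil\ge2$. Choose $a\in\{1,\dots,q\}$ such that $Z=\bigcup_{i\ge0}E_{a+iq}$ has at most $3\sqrt k$ edges. Call the numbers $a+iq$ *special*.

*A dual tree.* The edges of $Z$ partition the faces into connected components of the dual, which we call *clusters*. The intervals $[t,t+2)$ for special $t$ are disjoint. So by (1), if a cluster contains an edge of $E_t$ for a special $t$, then all its values lie in $[t,t+2)$.

In each cluster choose a *leader* with minimum $\phi$. Let $T^*$ consist of a spanning tree of each cluster, using edges of $Z$, and one *link* edge from each leader other than $f_0$ to its parent face. Following a link lowers the value of the current leader by at least $1$. Hence $T^*$ is a spanning tree of the dual.

*Adjacent faces are close in $T^*$.* Let $f$ and $g$ share an edge. We show that the $T^*$-path between them has fewer than $2(q+4)$ links. Its other edges lie in $Z$, so it then has $O(\sqrt k)$ edges.

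Let $\mu=\min(\phi(f),\phi(g))$. If $\mu<a+2$, then both values are below $q+4$, and each face reaches $f_0$ using fewer than $q+4$ links.

Otherwise let $t$ be the largest special number with $t\le\mu-2$. Then $\phi(f),\phi(g)<t+q+4$, and neither face has a vertex in $U_t$. So all their vertices lie in one component $C$ of $H-U_t$. The complement of $C$ is connected, because $U_t$ is connected and every other component is adjacent to it. The edges leaving $C$ belong to $E_t$. By (P2), all faces incident to them lie in one cluster $Q$, whose leader has value at least $t$.

Walk in $T^*$ from $f$ toward $f_0$, and stop at the first face with a vertex outside $C$. This face shares an edge with the previous one, so it also has a vertex in $C$. By (P1) it is incident to an edge leaving $C$, and so it lies in $Q$. On the way, the leader value fell by less than $q+4$, so the walk used fewer than $q+4$ links. The same holds for $g$, and moving within $Q$ needs no link. This proves the bound.

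*The cut.* By (P3), the edges outside $T^*$ form a spanning tree $T$ of $H$ whose fundamental cuts all have size $O(\sqrt k)$. The largest branch at a centroid of $T$ has between $(k-1)/3$ and $k/2$ vertices. Cutting off this branch leaves two connected sets of size at most $(2k+1)/3\le5k/6$.

Apart from Theorem 2.1, the construction makes a constant number of calls to the primitives of Section 2. ∎

Apply Lemma 4.1 recursively to $G$, down to single vertices. At cost $\tilde O(n)$ we get a binary tree of height $\eta=O(\log n)$. Its nodes are connected vertex sets, called ***pieces***.

The *boundary* $\partial X$ of a piece $X$ consists of the vertices of $X$ with a neighbor outside $X$, together with $\sigma$ if $\sigma\in X$. A *face list* of $X$ is a list of distinct vertices that occur in that order on the walk around a face of $G[X]$.

**Lemma 4.2.** *We have $\sum_X|\partial X|^2=O(n\log^3 n)$. At total cost $\tilde O(n)$, each $\partial X$ can be partitioned into at most $\eta+1$ face lists.*

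*Proof.* For a non-leaf piece $A$, let $Y_A$ be the set of endpoints of the edges between its children. Then $|Y_A|^2=O(|A|)$. Every vertex of $\partial X\setminus\{\sigma\}$ lies in $Y_A$ for a proper ancestor $A$ of $X$. By Cauchy–Schwarz,
$$|\partial X|^2\le(\eta+1)\Bigl(1+\sum_{A\supsetneq X}|Y_A\cap X|^2\Bigr).$$
Pieces of equal depth are disjoint, so $\sum_{X\subsetneq A}|Y_A\cap X|^2\le\eta|Y_A|^2$ for each $A$. Since $\sum_A|A|=O(n\eta)$, the first claim follows.

The set $V\setminus X$ is the union of at most $\eta$ pieces, namely the siblings of $X$ and of its ancestors. Each is connected, so it lies in a single face of $G[X]$, as do its edges to $X$. Assign each vertex of $\partial X\setminus\{\sigma\}$ to the corner of $G[X]$ through which one of its edges leaves $X$. If $\sigma\in X$, assign it to any of its corners. These corners lie on at most $\eta+1$ faces. List ranking orders them at cost $\tilde O(|X|)$. ∎

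### 4.2 Fast Relaxation in a Piece

Let $X$ be a piece such that $G[X]$ has no negative cycle. Its distances $d_X$ are all finite. Fix a face list $c_1,\dots,c_m$. For $a,b\in\partial X$ define
$$g_{ab}(i)=d_X(a,c_i)-d_X(b,c_i).$$
A *cyclic interval* is a set of cyclically consecutive positions, possibly none or all. The next lemma comes from the connectivity of additively weighted Voronoi cells (see, e.g., [4]).

**Lemma 4.3.** *For every $\theta$, the sets $\{i:g_{ab}(i)<\theta\}$ and $\{i:g_{ab}(i)\le\theta\}$ are cyclic intervals.*

*Proof.* Every nonempty set of the first form is also of the second form, so consider the second. Let
$$A=\{v\in X:d_X(a,v)-d_X(b,v)\le\theta\}.$$
If $v\in A$ and $y$ lies on a shortest path from $a$ to $v$, then
$$d_X(a,y)-d_X(b,y)=d_X(a,v)-d_X(y,v)-d_X(b,y)\le d_X(a,v)-d_X(b,v)\le\theta.$$
So $A$ is connected or empty. The symmetric argument, with paths from $b$, shows the same for $X\setminus A$. By (P4), no four vertices of the list alternate between these two sets. ∎

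**Lemma 4.4.** *Suppose $d_X$ is known on $\partial X\times\partial X$. After preprocessing of cost $\tilde O(|\partial X|^2)$, a relaxation with this matrix has cost $\tilde O(|\partial X|)$.*

*Proof.* By Lemma 4.2 it suffices to handle targets on one face list, with sources anywhere in $\partial X$. Put $c_{m+1}=c_1$.

*Skipping equal values.* For each source $a$, form the string of differences $d_X(a,c_{i+1})-d_X(a,c_i)$. The function $g_{ab}$ is constant on an interval exactly when the corresponding substrings of $a$ and $b$ are equal.

Following Karp, Miller and Rosenberg [14], give names to all substrings of length $1,2,4,\dots$, so that substrings of the same length have equal names exactly when they are equal. Length $1$ takes one sort of the differences, and each further length takes one sort of pairs of earlier names. The total cost is $\tilde O(|\partial X|^2)$.

Two overlapping names now test any interval for constancy. So from any position, binary search finds the nearest position on either side where $g_{ab}$ has a different value.

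*Finding extremes.* For every pair $a,b$ in parallel, we find a minimum of $g=g_{ab}$ in $O(\log^2 n)$ time. Assume that $g$ is not constant.

The sets $I=\{g<g(1)\}$ and $J=\{g>g(1)\}$ are cyclic intervals that avoid position $1$, so they are ordinary intervals. Find the first and last positions where $g\ne g(1)$. If both lie in $J$, then $I$ is empty and position $1$ is a minimum. Otherwise we have a member of $I$, and binary search finds the ends of $I$.

By Lemma 4.3, all $i<j<k$ in $I$ satisfy
$$g(j)\le\max(g(i),g(k)). \tag{2}$$
Maintain an interval $[l,r]\subseteq I$ that contains a minimum, starting with $I$. While $l<r$, let $i=\lfloor(l+r)/2\rfloor$, and let $j>i$ be the first position with $g(j)\ne g(i)$.

- If $j\le r$ and $g(j)<g(i)$, then by (2) no position in $[l,i]$ is a minimum. Set $l=i+1$.
- Otherwise, by (2) no position in $(i,r]$ has a value below $g(i)$. Set $r=i$.

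A minimum of $g_{ba}$ is a maximum of $g_{ab}$. By Lemma 4.3, $g_{ab}$ is nondecreasing along both routes around the cycle from its minimum to its maximum. Thus two binary searches find either set of Lemma 4.3, for any given $\theta$.

*Relaxing.* Given $\omega$ and the priorities, discard the sources with $\omega=\infty$. Source $a$ beats source $b$ at position $i$ if $g_{ab}(i)<\omega(b)-\omega(a)$, or if equality holds and $a$ has priority. These positions form a cyclic interval, which we can find in $O(\log n)$ time.

For a set $B$ of sources, store the winners at positions $1,\dots,m$ as a list of maximal runs. This list contains no pattern $a\dots b\dots a\dots b$, so it has at most $2|B|-1$ runs [7].

Compute the list by divide and conquer on $B$, as is usual for lower envelopes [2]. Overlaying the lists of the two halves gives $O(|B|)$ intervals with two candidates each. Split each interval into at most three runs, and then fuse adjacent runs with the same winner. This merge has cost $\tilde O(|B|)$, and the recursion has logarithmic depth. Finally, each $c_i$ finds its run by binary search. ∎

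### 4.3 The Shortest-Path Algorithm

For a piece $X$ with children $X_1,X_2$, let $K_X$ be the digraph on $S_X=\partial X_1\cup\partial X_2$ with the following arcs:

- an arc of weight $d_{X_i}(a,b)$ for all $a,b\in\partial X_i$ and $i=1,2$;
- the arcs of $G$ between $X_1$ and $X_2$, which we call *crossing arcs*.

Note that $\partial X\subseteq S_X$. The algorithm applies Theorem 3.3 to these graphs from the leaves up, and then passes the distances from $\sigma$ back down.

**Theorem 4.5.** *Given a planar digraph of size $n$ with real weights and a source, a deterministic algorithm with $\tilde O(n)$ work and polylogarithmic span finds a negative cycle if one exists. Otherwise it computes all distances from the source and a shortest-path tree. It only adds, subtracts and compares weights.*

*Proof. Upward pass.* For a single vertex $v$, we have $d_{\{v\}}(v,v)=0$. Now suppose that neither child of $X$ has a negative cycle, and that we know their boundary distances.

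Take a walk in $G[X]$ between vertices of $S_X$, and cut it at its crossing arcs. Each remaining part joins two boundary vertices of one child. So the walk yields a walk in $K_X$ of no greater weight. Conversely, each walk in $K_X$ expands to a walk in $G[X]$ of equal weight. Any negative cycle of $G[X]$ must use a crossing arc. Hence $K_X$ has a negative cycle if and only if $G[X]$ does, and otherwise its distances agree with $d_X$.

A relaxation in $K_X$ consists of two relaxations from Lemma 4.4 and a check of at most three crossing arcs per vertex. By Theorem 3.3, at cost $\tilde O(|S_X|^2)$ we either detect a negative cycle or obtain $d_X$ on $S_X\times S_X$.

Process pieces of equal depth in parallel, and stop if a negative cycle is detected. There are $O(\log n)$ depths, so by Lemma 4.2 the pass has cost $\tilde O(n)$.

*Downward pass.* Let $d(v)$ be the distance from $\sigma$ in $G$. For $v\in S_X$,
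$$d(v)=\min_{b\in\partial X}\bigl(d(b)+d_X(b,v)\bigr),$$
because on a shortest path to $v$, the longest suffix inside $X$ starts in $\partial X$. At the root, $\partial V=\{\sigma\}$ and $d(\sigma)=0$. Evaluating the formula directly has cost $\tilde O(|S_X|^2)$ and gives $d$ on the boundaries of both children. Every vertex lies in the boundary of its own leaf, so we obtain all distances.

*The tree.* Each reachable vertex of $G_0$ other than the source picks an incoming original arc $(u,v)$ with $d(u)+(0,w(u,v),1)=d(v)$. The third coordinate increases along these arcs, so they form a shortest-path tree.

*The cycle.* If a negative cycle was detected, number the arcs of $G_0$ as $e_1,e_2,\dots$. Using the test above, binary search for the least $i$ such that $e_1,\dots,e_i$ contain a negative cycle. Let $e_i=(u,v)$. Compute a shortest path from $v$ to $u$ using only $e_1,\dots,e_{i-1}$. Together with $e_i$, it forms a negative cycle. ∎

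### 4.4 Flows, Matchings and Related Applications

Our algorithm only adds, subtracts and compares weights, so Megiddo's parametric search [21] applies to it.

**Lemma 4.6.** *Let a planar digraph have weights that are affine functions of $\lambda$, and let $\lambda_0$ be given. Suppose there is a real $\lambda^*\ge\lambda_0$ such that, for all $\lambda\ge\lambda_0$, a negative cycle exists exactly when $\lambda>\lambda^*$. Then $\lambda^*$ can be computed at cost $\tilde O(n)$.*

*Proof.* Simulate the negative-cycle test in $\tilde O(1)$ synchronous steps, keeping $\lambda$ symbolic. Maintain $l\le\lambda^*<r$, initially $l=\lambda_0$ and $r=\infty$, such that the execution so far is valid for every $\lambda\in(l,r)$.

All computed weights are affine in $\lambda$, so each comparison has $O(1)$ critical values at which its outcome can change. In each step, sort the critical values in $(l,r)$. Locate $\lambda^*$ among them with $O(\log n)$ ordinary negative-cycle tests, and shrink $(l,r)$ so that it contains none. This decides all comparisons of the step.

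At the end, the test gives the same answer throughout $(l,r)$. This interval contains values above $\lambda^*$, so all its values are above $\lambda^*$. Hence $l=\lambda^*$. ∎

**Theorem 4.7.** *On planar graphs of size $n$, the following can be computed deterministically with $\tilde O(n)$ work and polylogarithmic span, or shown not to exist:*

1. *a flow that meets given real supplies and demands within given real arc capacities;*
2. *a perfect matching, if the graph is bipartite;*
3. *a maximum flow and a minimum cut between a given source and sink, for real arc capacities;*
4. *a directed cycle $C$ minimizing $w(C)/t(C)$, for real arc costs $w$ and positive arc times $t$.*

*Proof.* Parts 1–3 use the reduction of Miller and Naor [23].

(1) Treat each connected component separately. Its supplies and demands must balance. View an arc as two opposite *darts*, where the forward dart has the given capacity and the backward dart has capacity $0$. A flow is an antisymmetric function on darts, and it is feasible if it is at most the capacity $c$ on every dart.

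Using subtree sums, route the supplies along a spanning tree, ignoring capacities. Call the result $f_0$. In a connected plane graph, the circulations are exactly the differences of face potentials. So the flows that meet the demands are
$$f(e)=f_0(e)+\pi(\mathrm{left}(e))-\pi(\mathrm{right}(e))$$
for arbitrary functions $\pi$ on the faces.

For each dart $e$, create a dual arc from $\mathrm{right}(e)$ to $\mathrm{left}(e)$ of weight $c(e)-f_0(e)$. A feasible choice of $\pi$ exists exactly when this strongly connected planar digraph has no negative cycle. In that case the distances from any face are such a choice. Apply Theorem 4.5.

(2) Direct the edges from one side to the other, and use unit capacities, supplies and demands. On integer data, part 1 returns an integer flow. Here such a flow is a perfect matching.

(3) If the terminals lie in different components, the value is zero. Otherwise use part 1 with supply $\lambda$ at the source and demand $\lambda$ at the sink. The dual weights are affine in $\lambda$, so Lemma 4.6 with $\lambda_0=0$ finds the maximum value. Part 1 then gives the flow. Theorem 4.5 finds the vertices reachable from the source in the residual graph, and they define a minimum cut.

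(4) Test whether a cycle exists by giving every arc weight $-1$. If so, apply Lemma 4.6 to the weights $w-\lambda t$ with $\lambda_0=\min_e w(e)/t(e)$. This finds the minimum ratio $\lambda^*$. Under the lexicographic weights $(w-\lambda^*t,\,-1)$, the negative cycles are exactly the optimal ones, and Theorem 4.5 finds one. ∎

## 5 Weighted Longest Increasing Subsequence

Given values $a_1,\dots,a_n$ with real weights $w_i$, weighted LIS asks for a strictly increasing subsequence of maximum total weight. We call an increasing subsequence a *chain*, and allow the empty chain. We can then discard all nonpositive weights. Replacing $a_i$ by the rank of $(a_i,-i)$ makes the values a permutation and preserves chains. The DP recurrence is
$$dp[i]=w_i+\max\bigl(\{0\}\cup\{dp[j]:j<i,\ a_j<a_i\}\bigr).$$

Shen et al. [25] and Gu et al. [10] evaluate it with near-linear work and $\tilde O(k)$ span. The unweighted algorithm of Cao et al. [5] uses Tiskin's unit-Monge matrices [28], which do not accommodate real weights. Gawrychowski, Gorbachev and Kociumaka [9] multiply general Monge matrices sequentially, in time that depends on the size of their *cores*, defined below.

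Korogi [19] and Koo and Moschetti [18] recently gave sequential data structures for weighted range LIS that do not need a bound on the core. We derive the bound we need from a lemma of Korogi, and then parallelize the multiplication algorithm of [9].

### 5.1 Compact Range Matrices

For a matrix $A$ with indices starting at $0$, the *density* at $i,j\ge1$ is
$$A^\square(i,j)=A(i-1,j-1)+A(i,j)-A(i-1,j)-A(i,j-1).$$
The matrix is *supermodular* if all densities are nonnegative, that is, if $-A$ is Monge. Its *core* is the list of nonzero densities with their positions, and $\kappa(A)$ is their number.

The ***compact form*** of $A$ consists of row $0$, column $0$ and the core. We have
$$A(i,j)=A(i,0)+A(0,j)-A(0,0)+\sum_{i'\le i,\ j'\le j}A^\square(i',j').$$
So a range tree on the core gives any entry in $\tilde O(1)$ time.

Let $W$ be the total weight of the input. Consider a subsequence $P$ of $m$ elements, with indices and values both renumbered as $1,\dots,m$. For $0\le l,r\le m$ define
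$$R_P(l,r)=\begin{cases}\text{the maximum weight of a chain with indices in }(l,r], & l\le r,\\ W(r-l), & l>r.\end{cases}$$
For $l<i$, let $f_l(i)$ be the maximum weight of a chain that ends at $i$ and uses only indices above $l$. For $l\ge i$, let $f_l(i)=0$. For a set $A$ of elements, let $f_l(A)=\max(\{0\}\cup\{f_l(i):i\in A\})$.

We use the standard planar grid on $\{0,\dots,m\}^2$. It has rightward and upward arcs of weight zero, and an arc of weight $w_i$ from $(i-1,a_i-1)$ to $(i,a_i)$. For $l\le r$, the heaviest path from $(l,0)$ to $(r,m)$ has weight $R_P(l,r)$. For $l<i$, the heaviest path from $(l,0)$ to $(i,a_i)$ has weight $f_l(i)$.

**Lemma 5.1** (Korogi [19, Lemma 3.2]). *If all values in $A$ are smaller than all values in $B$, then the indices $l$ with $f_l(B)>f_l(A)$ form a prefix of $0,\dots,m$.*

*Proof.* Unions and intersections of prefixes are prefixes, and $f_l(q)>0$ holds on a prefix. So it suffices to consider single elements $p,q$ with $a_p<a_q$.

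The inequality $f_l(q)>f_l(p)$ fails for $l\ge q$. If $p<q$, it holds for all $l<q$, since $q$ extends any chain that ends at $p$.

Now let $q<p$ and $l<l'<q$. Heaviest paths from $(l,0)$ to $(p,a_p)$ and from $(l',0)$ to $(q,a_q)$ must meet. Exchanging their tails gives $f_l(p)+f_{l'}(q)\le f_l(q)+f_{l'}(p)$. Thus $f_l(q)-f_l(p)$ is nonincreasing for $l<q$. ∎

The next proof counts changes of decisions as the left end of the range moves. It is modeled on Klein's count of tree changes in multiple-source shortest paths [15].

**Lemma 5.2.** *The matrix $R_P$ is supermodular, and $\kappa(R_P)=O(m\log(m+1))$.*

*Proof.* The density at $(l,r)$ is $0$ if $l>r$, and it is $W-w_l\ge0$ if $l=r$. If $l<r$, heaviest paths from $(l-1,0)$ to $(r,m)$ and from $(l,0)$ to $(r-1,m)$ meet. Exchanging their tails shows that the density is nonnegative.

For the count, we describe an acyclic circuit that evaluates the DP for any given $l$. It has three kinds of nodes:

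- a *zero node*, which stands for the empty set;
- an *element node* for each $i$, with value $w_i+f_l(\{j<i:a_j<a_i\})$ if $l<i$, and value $0$ otherwise;
- *union nodes*, which compute $f_l(A\cup B)=\max(f_l(A),f_l(B))$, where all values in $A$ are smaller than all values in $B$.

Take a balanced binary tree of value intervals. For an interval $I$ of this tree, there are $|I|$ distinct nonempty sets of the form $\{j\le r:a_j\in I\}$. Unless $I$ is a leaf, each is the union of the corresponding sets for the two children of $I$. This accounts for $O(m\log(m+1))$ nodes, including one for every prefix $\{1,\dots,r\}$.

Each set $\{j<i:a_j<a_i\}$ is a union of $O(\log(m+1))$ such sets, which we join in increasing order of value. So the circuit has $O(m\log(m+1))$ nodes in all.

The *state* of a union node is whether $f_l(B)>f_l(A)$. The state of element node $i$ is whether $l<i$. By Lemma 5.1, every node changes state at most once as $l$ increases. Let $N_l$ be the number of nodes that change state between $l-1$ and $l$.

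Fix $l\ge1$. Call a node's value at $l-1$ minus its value at $l$ its *drop*. A node that keeps its state has either drop zero or the same drop as one of its inputs. So the drops of all nodes take at most $N_l+1$ distinct values.

For $r\ge l$, the drop of the node $\{1,\dots,r\}$ is $R_P(l-1,r)-R_P(l,r)$. This is monotone in $r$ by supermodularity, so it changes at most $N_l$ times. Its changes are exactly the nonzero densities $(l,r)$ with $r>l$. Therefore $\kappa(R_P)\le m+\sum_lN_l=O(m\log(m+1))$. ∎

### 5.2 Multiplication in Compact Form

Write $(A\otimes B)(i,k)=\max_j\bigl(A(i,j)+B(j,k)\bigr)$. We use the following bound, restated with the signs reversed.

**Theorem 5.3** ([9, Theorem 1.1]). *For supermodular real matrices of matching dimensions, $\kappa(A\otimes B)=O(\kappa(A)+\kappa(B))$.*

**Lemma 5.4.** *Given supermodular matrices $A,B$ in compact forms of total size $N$, the compact form of $A\otimes B$ can be computed at cost $\tilde O(N)$.*

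*Proof.* We use the recursion of [9], and find the border between its two subproducts by independent binary searches.

*Compress.* If the core of $A$ has no entry in row $i\ge1$, then row $i$ equals row $i-1$ plus a constant. The same holds in the product, with the same constant. Delete all such rows of $A$, and likewise all such columns of $B$. This only renumbers the core entries of the factors and of the product. The deleted entries of the product's row $0$ and column $0$ can be restored by prefix sums. Afterwards the product has at most $\kappa(A)+1$ rows and $\kappa(B)+1$ columns.

*Split.* If there is only one middle index $j$, the product has an empty core and we write it down directly. Otherwise split the middle indices into a lower and an upper half. Extract the compact forms of the submatrices by entry queries and by filtering the cores. Recursively compute the two products $C_1$ and $C_2$ in parallel. The required product is $C=\max(C_1,C_2)$.

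*Merge.* We claim that $C_2-C_1$ is nondecreasing in both indices. For $i<i'$, let $j_2$ attain $C_2(i,k)$ and let $j_1$ attain $C_1(i',k)$. Then $j_1<j_2$, so
$$A(i,j_2)+A(i',j_1)\le A(i,j_1)+A(i',j_2).$$
Adding $B(j_1,k)+B(j_2,k)$ gives $C_2(i,k)+C_1(i',k)\le C_1(i,k)+C_2(i',k)$. The argument for columns is symmetric.

For each row $i$, binary search finds the first column $t(i)$ in which $C_2>C_1$. If there is none, let $t(i)$ be the number of columns. The function $t$ is nonincreasing. The density of $C$ at $(i,k)$ equals that of $C_1$ if $k<t(i)$, and that of $C_2$ if $k>t(i-1)$. We obtain these densities by filtering the two cores.

The remaining positions satisfy $t(i)\le k\le t(i-1)$. Their number is at most the number of rows plus the number of columns. We compute their densities, and row $0$ and column $0$, by entry queries.

*Cost.* Consider a call with $q$ middle indices and $\kappa=\kappa(A)+\kappa(B)$. By Theorem 5.3, its split and merge have cost $\tilde O(\kappa+q)$. The same bound covers compression and restoration in its two children, whose outer dimensions are at most $\kappa+1$. At the root, these two steps have cost $\tilde O(N)$.

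The children receive disjoint sets of middle indices and of core entries. So each of the $O(\log N)$ levels has cost $\tilde O(N)$. ∎

### 5.3 The Algorithm

Split the input recursively *by value*. A subsequence $P$ of $m$ elements has a lower half $P_1$ and an upper half $P_2$. Define $\bar R_1$ and $\bar R_2$ like $R_P$, using the indices of $P$ but allowing only chains in $P_1$ and in $P_2$, respectively. We multiply these matrices from the leaves up, and then pass DP values down.

**Theorem 5.5.** *For $n$ elements with real weights, a maximum-weight increasing subsequence can be computed deterministically with $\tilde O(n)$ work and polylogarithmic span. For positive weights, so can all values $dp[i]$.*

*Proof. Upward pass.* We claim that $R_P=\bar R_1\otimes\bar R_2$.

Let $l\le r$. A chain is a chain in $P_1$ followed by a chain in $P_2$, so the maximum over middle indices $c\in[l,r]$ is $R_P(l,r)$. A middle index $c<l$ gives $-W(l-c)+\bar R_2(c,r)\le\bar R_2(l,r)$, which is the term for $c=l$. The case $c>r$ is symmetric.

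Now let $l>r$. All entries satisfy $\bar R_j(x,y)\le W(y-x)$. So the product is at most $W(r-l)$, and $c=l$ attains this. The claim follows.

Next we obtain the compact form of $\bar R_j$ from that of $R_{P_j}$. For $l<r$, the density of $\bar R_j$ is zero unless elements $l$ and $r$ both belong to $P_j$. In that case it is the corresponding density of $R_{P_j}$. The diagonal density is $W-w_l$ if $l\in P_j$, and $W$ otherwise. Below the diagonal the densities vanish. Row $0$ repeats entries of row $0$ of $R_{P_j}$, and column $0$ is given by the definition.

So by Lemma 5.2, $\bar R_j$ is supermodular and has a compact form of size $\tilde O(m)$. Lemma 5.4 then computes $R_P$ at cost $\tilde O(m)$. Over all $O(\log n)$ levels the cost is $\tilde O(n)$.

*Downward pass.* For $i\in P$, let $e_P(i)$ be the maximum weight of a chain of the whole input that lies before $i$ and whose values are all below those of $P$. At the root, $e_P=0$. For $i\in P_1$ we have $e_{P_1}(i)=e_P(i)$. For $i\in P_2$, using the indices of $P$,
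$$e_{P_2}(i)=\max_{1\le j\le m}\bigl(e_P(j)+\bar R_1(j-1,i-1)\bigr).$$

To see this, note that each term with $j\le i$ is the weight of an admissible chain. An optimal chain is covered by taking $j$ to be its first element in $P_1$, or $j=i$ if it has none. Terms with $j>i$ are at most $0$, since $e_P(j)\le W$.

The formula is the product of a row vector and a submatrix of $\bar R_1$. A row vector is supermodular with an empty core, so Lemma 5.4 evaluates the product at cost $\tilde O(m)$. At a leaf, $dp[i]=w_i+e_{\{i\}}(i)$.

Finally, each element finds a best predecessor with one range-maximum query. Pointer jumping from an element of maximum DP value extracts an optimal chain. ∎

## 6 Conclusion and Future Work

We showed that long dependence chains need not affect the span of planar shortest paths or weighted LIS. Both have deterministic algorithms with near-linear work and polylogarithmic span for arbitrary real weights, and so do the planar flow, matching and cycle problems of Theorem 4.7. We have not optimized the logarithmic factors or implemented the algorithms. Those factors, especially the ones from Theorem 2.1, would have to shrink for a practical version.

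General sparse digraphs remain open. So does weighted activity selection, another problem from [25], which is at least as hard as finding a shortest path in a DAG. Given a DAG on $1,\dots,n$ in topological order, turn each arc $(u,v)$ into an activity $[u,v)$ of weight $K(v-u)-w(u,v)$, where $K>2\sum_e|w(e)|$. If $n$ is reachable from $1$, then an optimal selection is a shortest path between them. A nearer goal is to extend Lemma 4.4, and with it Theorem 4.5, to graphs that exclude a fixed minor.
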